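\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
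\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Closed subgroups of the plane Cremona group]{The closed subgroups of the plane Cremona group that contain $\PGL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic zero, exactly one Zariski closed subgroup lies strictly between $\PGL_3$ and the plane Cremona group: the group of transformations whose Jacobian is a cube. Consequently, a transformation generates a dense subgroup together with $\PGL_3$ if and only if its Jacobian is not a cube. Over $\C$ the same holds for the Euclidean topology. We also obtain the analogous classification for $\Aut(\PP^1\times\PP^1)$, and in every dimension $n\geq2$ we find the smallest closed subgroup strictly containing $\PGL_{n+1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic $0$. The birational self-maps of $\PP^n$ over $\kk$ form the \emph{Cremona group} $\Cr_n(\kk)$. By the theorem of Noether and Castelnuovo, $\Cr_2(\kk)$ is generated by $\PGL_3(\kk)$ and the involution $(1/x,1/y)$. This article is about what happens when the involution is replaced by an arbitrary non-linear transformation and limits are allowed.

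Limits are taken in the \emph{Zariski topology} of Demazure and Serre \cite{Dem,Ser} or, if $\kk=\C$, in the finer \emph{Euclidean topology} of Blanc and Furter \cite{BF}. In all our statements, the words ``closed'' and ``dense'' may be read in either topology. Two kinds of closed subgroups are well understood. The maximal algebraic subgroups of $\Cr_2(\C)$ are classified in \cite{BlaAlg}, extending work of Enriques, and $\PGL_3(\C)$ is one of them. There are no non-trivial proper closed normal subgroups, by Blanc \cite{BlaSimple} in the plane and by Blanc and Zimmermann \cite{BZ} in all dimensions.

For polynomial automorphisms, the closed subgroups containing the affine group have been studied as well. Edo \cite{Edo} proved that a closed subgroup of $\Aut(\A^n)$ that strictly contains the affine group contains all tame automorphisms. In particular, the affine group is a maximal closed subgroup of $\Aut(\A^2)$; see also \cite{Fur}. To our knowledge, the corresponding problem for Cremona groups has not been solved, even in the plane. Its answer turns out to be different. Write $J(f)$ for the Jacobian determinant of $f\in\Cr_n(\kk)$ in the affine coordinates $x_1,\dots,x_n$, and put
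\[
C_r(n)=\{f\in\Cr_n(\kk)\mid J(f)\text{ is an $r$-th power in }\kk(x_1,\dots,x_n)\},\qquad C_r=C_r(2).
\]
By the chain rule, these sets are subgroups.

\begin{theorem}\label{main:plane}
There are exactly three closed subgroups of $\Cr_2(\kk)$ that contain $\PGL_3(\kk)$, namely $\PGL_3(\kk)\subsetneq C_3\subsetneq\Cr_2(\kk)$.
\end{theorem}

This gives a topological version of the theorem of Noether and Castelnuovo.

\begin{corollary}\label{main:dense}
Let $f\in\Cr_2(\kk)\setminus\PGL_3(\kk)$. The group generated by $\PGL_3(\kk)$ and $f$ is dense in $\Cr_2(\kk)$ if $J(f)$ is not a cube, and its closure is $C_3$ otherwise.
\end{corollary}

For example, $\PGL_3(\kk)$ and any one non-affine polynomial automorphism generate a dense subgroup of $C_3$. The number $3$ appears because it is the Fano index of $\PP^2$. On the quadric, squares take the place of cubes. Here $\Aut(\PP^1\times\PP^1)$ includes the exchange of the two factors.

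\begin{theorem}\label{main:quadric}
There are exactly three closed subgroups of $\Cr_2(\kk)$ that contain $\Aut(\PP^1\times\PP^1)$, namely $\Aut(\PP^1\times\PP^1)\subsetneq C_2\subsetneq\Cr_2(\kk)$.
\end{theorem}

The proofs have two ingredients. The first is to degenerate a transformation by composing it with diagonal maps. Conjugation by homotheties, which deforms a map to its derivative at a fixed point, is used in \cite{BZ} and \cite[Section~3]{UZ}; we use arbitrary weights, and degenerate along subvarieties as well as at points. The second ingredient is a set of generators for $C_3$ and $C_2$, which may be of independent interest. We call \emph{shear} a transformation $(x_1,\dots,x_{n-1},x_n+R)$ with $R\in\kk(x_1,\dots,x_{n-1})$.

\begin{theorem}\label{main:generators}
As abstract groups,
\begin{enumerate}
\item $C_3$ is generated by $\PGL_3(\kk)$, the shears, and $(x,x^3y)$;
\item $C_2$ is generated by $\Aut(\PP^1\times\PP^1)$ and the group $\PSL_2(\kk(x))$ acting on $y$.
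\end{enumerate}
\end{theorem}

We prove this by the Noether--Fano method with a boundary, as in the logarithmic Sarkisov program \cite{Cor,BM}. The point is that only divisors whose discrepancy is divisible by $r$ have to be controlled. The parity of discrepancies was used by Blanc and Hed\'en \cite{BH} as an obstruction to generation in odd dimensions; this is the invariant behind the groups $C_2(n)$.

For $n\geq3$ we do not classify the closed subgroups containing $\PGL_{n+1}(\kk)$, but we show that there is a smallest non-linear one.

\begin{theorem}\label{main:higher}
Let $n\geq2$, and let $G_{\min}$ be the closure of the group generated by $\PGL_{n+1}(\kk)$ and all shears. Every closed subgroup of $\Cr_n(\kk)$ that strictly contains $\PGL_{n+1}(\kk)$ contains $G_{\min}$. We have $G_{\min}\subset C_{n+1}(n)\neq\Cr_n(\kk)$, and for $n\geq 3$ the group $G_{\min}$ contains a copy of $\Cr_{n-2}(\kk)$.
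\end{theorem}

\section{Closed subgroups and degenerations}

\subsection{The two topologies}
Let $A$ be a variety. A birational self-map of $A\times\PP^n$ over $A$ that restricts to an isomorphism between open subsets surjecting onto $A$ gives a map $A(\kk)\to\Cr_n(\kk)$. Such maps are called \emph{morphisms}. A subset of $\Cr_n(\kk)$ is Zariski closed if its preimage under every morphism is closed. Locally on $A$, a morphism is given by a tuple $[h_0:\dots:h_n]$ of forms of the same degree, possibly with a common factor, whose coefficients are regular functions \cite[Section~2]{BF}.

Of the Euclidean topology we only use that it refines the Zariski topology \cite[Section~5]{BF} and that morphisms are Euclidean continuous \cite[Lemma~2.11]{BZ}. In both topologies translations and inversion are homeomorphisms, so the closure of a subgroup is a subgroup.

\begin{lemma}\label{lem:closed}
For $n,r\geq2$, the group $C_r(n)$ is a proper closed subgroup of $\Cr_n(\kk)$. Moreover, $\PGL_{n+1}(\kk)\subsetneq C_{n+1}(n)$ and $\Aut(\PP^1\times\PP^1)\subsetneq C_2$.
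\end{lemma}

\begin{proof}
Let $f$ be given by forms $h_0,\dots,h_n$ of degree $e$, and let $D=\det(\partial h_i/\partial x_j)$. By Euler's formula, $J(f)$ is the restriction of $D/(e\,h_0^{n+1})$ to $x_0=1$. Hence $f\in C_r(n)$ if and only if the non-zero form $x_0^s\,h_0^{(r-1)(n+1)}D$ is an $r$-th power, where $s\geq0$ is chosen to make its degree divisible by $r$. The $r$-th powers form a closed subset of the projective space of forms, so $C_r(n)$ is closed.

The formula also gives $\PGL_{n+1}(\kk)\subset C_{n+1}(n)$, and the case $n=1$ gives $\Aut(\PP^1\times\PP^1)\subset C_2$. Finally, shears have Jacobian $1$, whereas $(x_1,\dots,x_{n-1},x_1x_n)$ has Jacobian $x_1$.
\end{proof}

\subsection{Degenerations}
Let $\mathcal O$ be the localisation of $\kk[t,x_1,\dots,x_n]$ at the prime ideal $(t)$.

\begin{lemma}\label{lem:limit}
Let $G\subset\Cr_n(\kk)$ be closed. Let $F\in\Cr_n(\kk(t))$ be such that $F_t\in G$ for all but finitely many $t\in\kk$. Suppose that the components of $F$ lie in $\mathcal O$ and that their reductions modulo $t$ define a dominant map $F_0$. Then $F_0$ is birational and belongs to $G$.
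\end{lemma}

\begin{proof}
The birational map $(t,x)\mapsto(t,F_t(x))$ is defined at the generic point of $\{t=0\}$ and fixes it. It induces a local endomorphism of the valuation ring $\mathcal O$ that is bijective on the fraction field, hence an automorphism. So $t\mapsto F_t$ is a morphism on a neighbourhood of $0$, and the preimage of $G$ under it is closed and cofinite.
\end{proof}

For $w\in\Z^n$ put $\delta_w=(t^{w_1}x_1,\dots,t^{w_n}x_n)$. For a non-zero rational function $\varphi$, define the \emph{order} $\nu_w(\varphi)$ and the non-zero \emph{initial form} $\ini_w(\varphi)$ by
\[
\varphi\circ\delta_w=t^{\nu_w(\varphi)}\bigl(\ini_w(\varphi)+O(t)\bigr).
\]

\begin{lemma}\label{lem:initial}
Let $G$ be a closed subgroup containing the diagonal torus, and let $f=(f_1,\dots,f_n)\in G$. If the $\ini_w(f_i)$ are algebraically independent, then $\ini_w(f)=(\ini_w(f_1),\dots,\ini_w(f_n))$ belongs to $G$, and
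\[
\nu_w(J(f))=\sum_i\nu_w(f_i)-\sum_i w_i.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:limit} to $F=\delta_{w'}^{-1}f\delta_w$, where $w'_i=\nu_w(f_i)$. The formula says that $J(F)$ is a unit of $\mathcal O$, which holds because $J(F_0)\neq0$.
\end{proof}

\section{A non-linear transformation produces all shears}

In this section we write the coordinates as $(x,y)$, with $x=(x_1,\dots,x_{n-1})$, and put $\partial_j=\partial/\partial x_j$. For a closed subgroup $G$ containing the affine group $\Aff_n(\kk)$, let
\[
W=\{R\in\kk(x)\mid (x,y+R(x))\in G\}.
\]
This is a $\kk$-vector space that contains the affine functions and is stable under affine substitutions in $x$. By Lemma~\ref{lem:limit}, it is stable under limits as $t\to0$.

\begin{lemma}\label{lem:velocity}
Let $R\in W$, and let $g\in\Cr_n(\kk(t))$ be a family of elements $g_t\in G$ with $g_0=\id$. Suppose that the components of $g$ are regular at the generic point of $\{t=0,\ y=R(x)\}$. Let $V$ be the vector field $\frac{d}{dt}g_t|_{t=0}$. Then $V(y-R)|_{y=R}\in W$.
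\end{lemma}

\begin{proof}
After conjugating by the shear $(x,y+R)$, we may assume that $R=0$. Write $g_t=(x+t\xi,y+t\eta)$, where $\xi$ and $\eta$ are regular at the generic point of $\{t=y=0\}$. Conjugation by $(x,ty)$ gives
\[
\bigl(x+t\xi(t,x,ty),\ y+\eta(t,x,ty)\bigr),
\]
whose value at $t=0$ is $(x,y+\eta(0,x,0))$. Now apply Lemma~\ref{lem:limit}.
\end{proof}

\begin{proposition}\label{pro:shears}
Let $n\geq2$. A closed subgroup $G$ that strictly contains $\PGL_{n+1}(\kk)$ contains all shears.
\end{proposition}

\begin{proof}
Take $f\in G$ of degree at least $2$. The strict preimage $X$ of a general hyperplane $H$ is an irreducible hypersurface of degree at least $2$. Choose $p\in X$ at which $f$ is a local isomorphism. Since $X$ is smooth at $p$ and is not a hyperplane, there is a line tangent to $X$ at $p$ that is not contained in $X$. Composing with projective transformations, we arrange that $p=f(p)=0$, that $df_0=\id$, and that this line is the $x_1$-axis. Then $H$ contains the axis but not its image. So the restrictions of $f_2,\dots,f_n$ to the axis are not all zero. Let $m\geq2$ be their smallest order of vanishing at $0$. For $w=(1,m,\dots,m)$, Lemma~\ref{lem:initial} gives
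\[
\ini_w(f)=(x_1,x_2+c_2x_1^m,\dots,y+c_nx_1^m)\in G,
\]
where some $c_i$ is non-zero. A linear conjugation shows that $x_1^m\in W$. Taking finite differences and linear substitutions, we see that $W$ contains all polynomials of degree at most $2$.

The projective involution $(1/x_1,x_2/x_1,\dots,y/x_1)$ conjugates $(x,y+x_1^2)$ to $(x,y+1/x_1)$. Hence $G$ contains the three one-parameter groups
\[
x_j\mapsto x_j+ty,\qquad x_j\mapsto x_j+t/y,\qquad (x,y)\mapsto\frac{(x,y)}{1-tx_j}.
\]
By Lemma~\ref{lem:velocity}, for every non-zero $R\in W$ and every $j$ we have
\begin{equation}\label{eq:rules}
R\,\partial_jR\in W,\qquad \frac{\partial_jR}{R}\in W,\qquad x_j\Bigl(R-\sum_ix_i\partial_iR\Bigr)\in W.
\end{equation}
Polarising the first rule gives $\partial_j(RR')\in W$ for $R,R'\in W$. So if $W$ contains all polynomials of degree at most $e\geq2$, it contains those of degree at most $2e-1$. Thus $\kk[x]\subset W$. For polynomials $P\neq0$ and $Q$, the second rule gives
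\[
\partial_j\Bigl(\frac QP\Bigr)=\lim_{t\to0}\frac1t\Bigl(\frac{\partial_j(P+tQ)}{P+tQ}-\frac{\partial_jP}{P}\Bigr)\in W.
\]
So $W$ contains all partial derivatives of rational functions. The third expression in \eqref{eq:rules} equals $(n+1)x_jR-\sum_i\partial_i(x_ix_jR)$, and therefore $x_jW\subset W$. Finally, any $R\in\kk(x)$ can be written as $\partial_1(x_1R)-x_1\partial_1R$, so it lies in $W$.
\end{proof}

\begin{corollary}\label{cor:cube}
A closed subgroup $G\subset\Cr_2(\kk)$ that strictly contains $\PGL_3(\kk)$ contains $(x,x^3y)$.
\end{corollary}

\begin{proof}
Conjugating the projective involution $(x/y,1/y)$ by $(x,y+x^2)$ gives
\[
\Bigl(\frac{x}{x^2+y},\frac{y}{(x^2+y)^2}\Bigr)\in G.
\]
Its initial form for $w=(0,1)$ is $(1/x,y/x^4)$. Composing with the projective involution $(1/x,y/x)$ gives $(x,y/x^3)\in G$.
\end{proof}

\begin{proposition}\label{pro:quadric}
A closed subgroup $G\subset\Cr_2(\kk)$ that strictly contains $\Aut(\PP^1\times\PP^1)$ contains $\PSL_2(\kk(x))$.
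\end{proposition}

\begin{proof}
Let $f\in G\setminus\Aut(\PP^1\times\PP^1)$. At a general point, the derivative of $f$ is neither diagonal nor antidiagonal, so it does not normalise the diagonal torus $T$. It belongs to $G$, by translating and applying Lemma~\ref{lem:initial} with $w=(1,1)$. The conjugates of $T$ under $G\cap\GL_2(\kk)$ generate a connected algebraic group that strictly contains $T$ and is normalised by $(y,x)$. This group is $\GL_2(\kk)$, so $\Aff_2(\kk)\subset G$.

Now $W$ contains $x$ and is stable under M\"obius substitutions. It is also stable under differentiation, which is a limit of difference quotients. So it contains all $(x-a)^{-m}$ and all $x^m$, and $W=\kk(x)$. The shears and their conjugates by $(x,1/y)$ generate $\PSL_2(\kk(x))$.
\end{proof}

\section{Generators of $C_3$ and $C_2$}

No topology is used in this section. Let $r\in\{2,3\}$. We put $P=\PP^2$ if $r=3$ and $P=\PP^1\times\PP^1$ if $r=2$, and write $K_P=-rH$. A \emph{model} is a smooth projective surface with function field $\kk(x,y)$. A \emph{divisor} is an irreducible curve on some model, identified with its valuation. We denote by $a_Y(v)$ the log discrepancy of a divisor $v$ over a model $Y$.

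\begin{definition}
The \emph{class} of a divisor $v$ is $[v]=1+\ord_v(dx\wedge dy)\in\Z/r\Z$.
\end{definition}

All curves on $P$ have class $1$, and the elements of $C_r$ preserve classes. On any model $Y$ we have
\begin{equation}\label{eq:class}
[v]\equiv a_Y(v)+\sum_{C\subset Y}([C]-1)\,v(C)\pmod r.
\end{equation}

\subsection{A Noether--Fano inequality}
Fix $f\in C_r$. The pull-back of $|H|$ by $f$ defines on every model a linear system $M$ without fixed components. Let $X$ be a model, $\Delta$ a $\Q$-divisor on $X$, and $c>0$ a rational number. We write $\M=cM$; its multiplicities and intersection numbers are $c$ times those of a general member of $M$. Put
\[
h(v)=a_X(v)-v(\Delta)-v(\M).
\]
On a model $Y$ dominating $X$, the function $h$ is given by the same formula, with $\Delta$ replaced by $\Delta_Y=\sum_{C\subset Y}(1-h(C))C$ and $\M$ by its strict transform.

\begin{lemma}\label{lem:NF}
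If $K_X+\Delta+\M$ is nef and $h(v)\geq1$ for all divisors $v$ of class $1$, then $c\geq r$.
\end{lemma}

\begin{proof}
Choose $Y$ dominating $X$ on which $f$ becomes a morphism $\pi\colon Y\to P$. Then $K_Y+\Delta_Y+c\,\pi^*H$ is nef. A curve that is not contracted by $\pi$ has class $1$, so its coefficient in $\Delta_Y$ is at most $0$. Intersecting with $\pi^*H$ gives $0\leq(K_P+cH)\cdot H=(c-r)H^2$.
\end{proof}

We call a curve \emph{ordinary} if it has class $1$ and $h=1$. We call a point $q\in Y$ \emph{safe} if $h(v)\geq1$ for every divisor $v$ of class $1$ centred at $q$. The next three lemmas give criteria for safety.

\begin{lemma}\label{lem:safe1}
Suppose that $h\leq1$ on all curves through $q$, and that $h\geq1$ on the exceptional curve of the blow-up of $q$. Then $q$ is safe.
\end{lemma}

\begin{proof}
Near $q$, the divisor $\Delta_Y+\M$ is effective and has multiplicity at most $1$. Such a pair is canonical at $q$ \cite[Theorem~4.5]{KM}.
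\end{proof}

\begin{lemma}\label{lem:safe2}
Let $r=3$. Suppose that all curves through $q$ are ordinary, except perhaps a smooth curve $E$ and a smooth curve $E'$ transversal to it. The curve $E'$ may be absent, in which case the conditions on it are void. Suppose that $\iota=(\M\cdot E)_q$ satisfies $\iota\leq3/4$ and $\iota\leq h(E')$. Then $q$ is safe in each of the following cases:
\begin{enumerate}
\item $h(E)\geq1$;
\item $h(E)\geq1/2$, $[E]=2$ and $[E']=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a divisor of class $1$ centred at $q$, and put $\lambda=a_Y(v)-v(E)-v(E')\geq0$. If $\iota>0$, the pair $(Y,E+\M/\iota)$ is log canonical at $q$ by inversion of adjunction \cite[Theorem~5.50]{KM}. So $v(\M)\leq\iota\,(\lambda+v(E'))$, and this is trivially true if $\iota=0$. Therefore
\[
h(v)=\lambda+h(E)v(E)+h(E')v(E')-v(\M)\geq\frac\lambda4+h(E)v(E).
\]
This settles the first case. In the second case, \eqref{eq:class} gives $\lambda+2v(E)\equiv1\pmod3$. Since $v(E)\geq1$, we get $\lambda+2v(E)\geq4$, and so $h(v)\geq1$.
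\end{proof}

\begin{lemma}\label{lem:safe3}
Let $r=3$. Suppose that the only non-ordinary curve through $q$ is a smooth curve $E$ with
\[
[E]=2,\qquad 1/2\leq h(E)\leq1,\qquad (\M\cdot E)_q\leq3/2.
\]
Suppose that $h\geq1$ on each divisor obtained by blowing up $q$ and then a point of the exceptional curve that is not on the strict transform of $E$. Then $q$ is safe.
\end{lemma}

\begin{proof}
Put $q_1=q$. Let $E_i$ be the exceptional curve of the blow-up of $q_i$, and let $q_{i+1}$ be its intersection with the strict transform of $E$. The multiplicities $\mu_i$ of $\M$ at the $q_i$ are non-increasing, and their sum is at most $3/2$. We have
\[
[E_i]=2i+1,\qquad h(E_i)=1+i\,h(E)-(\mu_1+\dots+\mu_i)\geq\frac{i-1}2.
\]
By Lemma~\ref{lem:safe1} we may assume that $h(E_1)<1$.

Let $v$ be a divisor of class $1$ centred at $q$. If $v=E_k$ for some $k$, then $3$ divides $k$, and $h(v)\geq1$. Otherwise there is a $k\geq1$ such that, after $k$ blow-ups, $v$ is centred at a point $q'\in E_k$ different from $q_{k+1}$. If $k=1$, then $q'$ is safe by the hypothesis and Lemma~\ref{lem:safe1}. If $k\geq2$, the only curves through $q'$ that can fail to be ordinary are $E_k$ and $E_{k-1}$. Moreover,
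\[
(\M\cdot E_k)_{q'}\leq\mu_k\leq\frac34,\qquad h(E_{k-1})\geq\frac32-(\mu_1+\dots+\mu_{k-1})\geq\mu_k.
\]
So $q'$ is safe, by case (2) of Lemma~\ref{lem:safe2} if $k=2$ and by case (1) if $k\geq3$.
\end{proof}

\subsection{The choice of a ruled model}
A \emph{ruled model} is a model on which the function $x$ defines a $\PP^1$-bundle over $\PP^1$. Let $\mu\geq1$ be the degree of $M$ on a fibre $F$. We fix the following data.

If $r=2$, we put $X_0=\PP^1\times\PP^1$, $\Delta=0$ and $c=2/\mu$.

If $r=3$, we let $X_0$ be the blow-up of $\PP^2$ at the base point of the pencil $x=\text{const}$. Its exceptional curve $S$ has class $2$, and is a section on every ruled model. We put $\Delta=S/2$ and $c=3/(2\mu)$.

In both cases $(K_X+\Delta+\M)\cdot F=0$ on every ruled model $X$. We write $h_X$ for the corresponding function $h$.

\begin{proposition}\label{pro:ruled}
There is a ruled model $X$ all of whose fibres have class $1$, and such that $h_X(v)\geq1$ for all divisors $v$ of class $1$.
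\end{proposition}

\begin{proof}
For $b\in\PP^1$, call a divisor $v$ a \emph{vertex over $b$} if $v(F_b)=1$, where $F_b$ is the fibre over $b$. The vertices over $b$ are the divisors that become the fibre over $b$ after a sequence of elementary transformations over $b$.

Let $X$ and $X'$ be ruled models. On a common resolution, $\sum_C(h_X-h_{X'})(C)\,C$ is supported in fibres and is numerically trivial on all their components. Hence it is a linear combination of full fibres. So there are rational numbers $e_b$ such that
\begin{equation}\label{eq:change}
h_X(v)-h_{X'}(v)=\sum_be_b\,v(F_b)\quad\text{for all }v.
\end{equation}

The function $h_{X_0}$ takes values in $\frac1{2\mu}\Z$. On the vertices over $b$, it is bounded below by its minimum on the components of the fibre in a log resolution of $F_b+\Delta+\M$. So we can choose a vertex $v_b$ that minimises $h_{X_0}$ among the vertices of class $1$ over $b$. If $M$ has no base point on $F_b\subset X_0$, we can and do take $v_b=F_b$. Let $X$ be the ruled model with fibres $v_b$, and put $h=h_X$. By \eqref{eq:change},
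\begin{equation}\label{eq:vertices}
h(v)\geq1\quad\text{for every vertex $v$ of class $1$.}
\end{equation}

Horizontal divisors of class $1$ are ordinary, so it remains to treat the divisors lying over a given point $b$. Let $O$ minimise $h$ among \emph{all} vertices over $b$; then $h(O)\leq1$. Let $X'$ be a ruled model with fibre $O$. By \eqref{eq:change}, the function $h$ is computed near $O$ by the boundary $\Delta+(1-h(O))O$ on $X'$. In view of \eqref{eq:vertices}, it suffices to show that every point $q\in O$ is safe. The exceptional curve $O_q$ of the blow-up of $q$ is a vertex, so
\begin{equation}\label{eq:neighbour}
h(O_q)=h(O)+1-\mult_q(\Delta+\M)\geq h(O).
\end{equation}
Its class is $[O]+2$ if $r=3$ and $q\in S$, and $[O]+1$ otherwise.

If $O$ or $O_q$ has class $1$, then $h(O_q)\geq1$ by \eqref{eq:vertices} and \eqref{eq:neighbour}, and Lemma~\ref{lem:safe1} applies. This proves the proposition for $r=2$. For $r=3$, two cases remain.

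Suppose that $[O]=2$ and $q\notin S$. The blow-up of $O\cap S$ is a vertex of class $1$, and \eqref{eq:vertices} and \eqref{eq:neighbour} at this point give $h(O)\geq1/2$. We have $\M\cdot O=3/2$. The divisors in the last hypothesis of Lemma~\ref{lem:safe3} are vertices of class $1$. So that lemma shows that $q$ is safe.

Suppose that $[O]=0$ and $q\in S$. By \eqref{eq:neighbour}, the multiplicity $\sigma$ of $\M$ at $q$ is at most $1/2$. The curve $E=O_q$ has class $2$, and $h(E)=h(O)+1/2-\sigma$. By Lemma~\ref{lem:safe1} we may assume that $h(E)<1$. The blow-up of $E\cap S$ is a vertex of class $1$. Hence $E\cap S$ is safe by Lemma~\ref{lem:safe1}, and $h(E)\geq1/2$ as in the previous case. It follows that $h(O)\geq\sigma=\M\cdot E$. So all other points of $E$ are safe by Lemma~\ref{lem:safe2}, where $E'=O$ at the point $E\cap O$.
\end{proof}

\subsection{The descent}

\begin{proof}[Proof of Theorem~\ref{main:generators}]
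(1) Let $\Gamma\subset C_3$ be the group generated by the listed elements. Conjugating $(x,x^3y)$ by translations, we see that $\Gamma$ contains every map $(x,\psi(x)y+R(x))$ in which $\psi$ is a cube. Let $f\in C_3$, let $d$ be its degree, and let $\mu$ be as above. Replacing $f$ by an element of $f\Gamma$, we may assume that the positive integer
\[
N=\min(d,2\mu)
\]
is minimal on this coset. We show that $d=1$.

Suppose first that $N=d$. Let $p_1\in\PP^2$, and let $m_1$ be the multiplicity of $M$ there. A projective transformation moves $p_1$ to the base point of the pencil $x=\text{const}$, so minimality gives $2(d-m_1)\geq d$, that is, $m_1\leq d/2$. Let $p_2$ lie on the exceptional curve $E$ of $p_1$, and let $p_3$ lie on the exceptional curve of $p_2$ but not on $E$. We claim that the multiplicities of $M$ at these points satisfy
\begin{equation}\label{eq:three}
m_1+m_2+m_3\leq d.
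\end{equation}
If the three points are collinear, this is B\'ezout's theorem. Otherwise they form the $2$-jet of a smooth conic. The group $\PGL_3(\kk)$ acts transitively on such jets, and the base points of the quadratic map $(x,y+x^2)$ form one of them. So $f\Gamma$ contains a map of degree $2d-m_1-m_2-m_3$, and \eqref{eq:three} follows from minimality.

Now take $X=\PP^2$, $\Delta=0$ and $c=3/d$. If $cm_1\leq1$, then $p_1$ is safe by Lemma~\ref{lem:safe1}. Otherwise, $E$ has class $2$ and satisfies $1/2\leq h(E)=2-cm_1<1$ and $\M\cdot E\leq3/2$. The exceptional curve of $p_3$ has $h=4-c(m_1+m_2+m_3)\geq1$. So all points of $E$ are safe by Lemma~\ref{lem:safe3}. As $K_X+\M\equiv0$, Lemma~\ref{lem:NF} gives $c\geq3$, that is, $d=1$.

Suppose now that $N=2\mu$; we derive a contradiction. Let $X$ be as in Proposition~\ref{pro:ruled}, and write $K_X+S/2+\M\equiv eF$. Since $c=3/(2\mu)<3$, Lemma~\ref{lem:NF} gives $e<0$. All curves on $X$ except $S$ have class $1$, so $K_X-S$ is divisible by $3$. Intersecting with $S$ gives $S^2\equiv2\pmod3$. Let $Z$ be a section of minimal self-intersection $-m\leq0$. Then
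\begin{equation}\label{eq:negative}
m-2+\tfrac12\,S\cdot Z+\M\cdot Z=e<0,\qquad \M\cdot Z\geq0.
\end{equation}
If $Z=S$, then $m<4$ and $m\equiv1\pmod3$, so $m=1$. If $Z\neq S$, put $s=S\cdot Z\geq0$. Then $2m+s<4$ and $S^2=m+2s\equiv2\pmod3$, so $m=0$ and $s=1$. In both cases \eqref{eq:negative} becomes $\M\cdot Z<3/2$, that is,
\[
M\cdot Z<\mu.
\]

In the first case, contracting $S$ gives a plane with affine coordinates $(x,y')$, on which $M$ has degree $\mu+M\cdot S<N$. In the second case, $X=\PP^1\times\PP^1$ has coordinates $(x,z)$ with $S=\{x=z\}$, and we put $y'=1/(x-z)$. In either case $y'$ is a coordinate on the generic fibre with its pole on $S$, so $y'=\psi(x)y+R(x)$. The form $dx\wedge dy'=\psi\,dx\wedge dy$ has order zero along the fibres of $X$ over $\A^1$, and these fibres have class $1$. Hence $\psi$ is a cube, and $(x,y')\in\Gamma$. In the first case, this contradicts the minimality of $N$. In the second case, $(z,y')=(x-1/y',y')$ also lies in $\Gamma$, and $M$ has degree less than $\mu$ on the curves $z=\text{const}$. This again contradicts minimality.

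(2) Let $\Gamma\subset C_2$ be the group generated by the listed elements. The Jacobian of an element of $\PGL_2(\kk(x))$ is its determinant up to a square, so $\PGL_2(\kk(x))\cap C_2=\PSL_2(\kk(x))$. Let $f\in C_2$ be such that $\mu$ is minimal on $f\Gamma$.

Suppose that $\mu>1$, so that $c<2$. Let $X$ be as in Proposition~\ref{pro:ruled}. Then $K_X+\M\equiv eF$ with $e<0$, by Lemma~\ref{lem:NF}. All curves on $X$ have class $1$, so $K_X$ is divisible by $2$, and a minimal section $Z$ has even self-intersection $-m$. From $m-2+\M\cdot Z<0$ we get $m=0$ and $M\cdot Z<\mu$. So $X=\PP^1\times\PP^1$, with coordinates $(x,z)$. Both $dx\wedge dz$ and $dx\wedge dy$ have even order along every curve on $X$, hence $(x,z)\in\PSL_2(\kk(x))$. Then $(z,x)\in\Gamma$, which contradicts the minimality of $\mu$.

Therefore $\mu=1$, and $f$ maps the general curves $x=\text{const}$ to fibres of one of the two rulings. After composing with an automorphism of $\PP^1\times\PP^1$, we have $f\in\PGL_2(\kk(x))\cap C_2\subset\Gamma$.
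\end{proof}

\section{Proofs of the main theorems}

It remains to show that $C_2$ and $C_3$ are maximal among closed subgroups. A matrix $B\in\GL_2(\Z)$ defines the monomial map $(x^{B_{11}}y^{B_{12}},x^{B_{21}}y^{B_{22}})$. This map lies in $C_r$ if and only if $B$ preserves the linear form $\phi\colon\Z^2\to\Z/r\Z$, $(a,b)\mapsto a+b$.

\begin{lemma}\label{lem:weights}
Let $r\in\{2,3\}$ and let $w\in\Z^2$ be primitive. There is a matrix $B\in\GL_2(\Z)$ preserving $\phi$ such that $Bw=(1,j)$ with $0\leq j<r$.
\end{lemma}

\begin{proof}
Complete $w$ to a basis $(w,w')$. We can arrange that $\phi(w')=1$: if $\phi(w)\neq0$, add a multiple of $w$ to $w'$; if $\phi(w)=0$, then $\phi(w')=\pm1$, and we change the sign of $w'$ if necessary. Choose $j$ with $1+j\equiv\phi(w)$, and send $w$ to $(1,j)$ and $w'$ to $(0,1)$.
\end{proof}

\begin{proposition}\label{pro:maximal}
Let $r\in\{2,3\}$. A closed subgroup $G\subset\Cr_2(\kk)$ that strictly contains $C_r$ is equal to $\Cr_2(\kk)$.
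\end{proposition}

\begin{proof}
Let $f=(f_1,f_2)\in G\setminus C_r$. There is an irreducible curve in $\A^2$ along which the order of $J(f)$ is not divisible by $r$. Translate a general point of this curve to the origin, and put $\nu=\nu_{(1,1)}$. Then
\begin{equation}\label{eq:order}
\nu(J(f))\not\equiv0\pmod r,
\end{equation}
and this condition is preserved if we compose $f$ on the left with elements of $C_r$. As a map to $\PP^2$, the transformation $f$ is defined at the origin. After a translation of the target, $f(0)$ is the origin or a point at infinity. So $(\nu(f_1),\nu(f_2))\neq(0,0)$.

Consider $\nu$ as the exceptional divisor over the origin, and put
\[
\lambda(f)=1+\ord_\nu\Bigl(\frac{df_1}{f_1}\wedge\frac{df_2}{f_2}\Bigr).
\]
This integer is non-negative, since a logarithmic form has at most a simple pole. Among the elements of $C_rf$ whose components do not both have order zero, replace $f$ by one for which $\lambda$ is minimal. Monomial maps do not change $\lambda$. So by Lemma~\ref{lem:weights} we may assume that $\nu(f_1)=m\geq1$ and $\nu(f_2)=jm$, where $0\leq j<r$.

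Let $g_1,g_2$ be the initial forms of $f_1,f_2$. Suppose that $g_2/g_1^j$ is a constant $b$. Replacing $f_2$ by $f_2-bf_1^j$ then increases $\nu(f_2)$ and does not change $df_1\wedge df_2$. This lowers $\lambda$, which is impossible. So $g_2/g_1^j$ is a non-constant function of $u=y/x$. Since $g_1$ is homogeneous of non-zero degree, $g_1$ and $g_2$ are algebraically independent. By Lemma~\ref{lem:initial}, $g=(g_1,g_2)$ is birational and lies in $G$. In particular, $m=1$, and $g_2/g_1^j$ generates $\kk(u)$. The same lemma gives $\nu(J(f))=j-1$, so $j-1=\pm1$ by \eqref{eq:order}.

After composing $g$ on the right with an element of $\GL_2(\kk)$, we have
\[
g=\bigl(x\psi(u),\ x^j\psi(u)^ju\bigr)
\]
for some $\psi\in\kk(u)^*$. Composing on the right with $(x,y+bx)$ and on the left with $(x,y-bx^j)$ replaces $\psi(u)$ by $\psi(u+b)$. So we may assume that $\psi(0)\neq0,\infty$. Then
\[
\ini_{(0,1)}(g)=\bigl(\psi(0)x,\ \psi(0)^jx^{j-1}y\bigr)\in G,
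\]
and hence $(x,xy)\in G$. This map and $(y,x)$ generate all monomial maps, among them $(1/x,y/x)$ and $(1/x,1/y)$. The first of these generates $\PGL_3(\kk)$ together with $\Aff_2(\kk)$. By the theorem of Noether and Castelnuovo, $G=\Cr_2(\kk)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:plane}, Corollary~\ref{main:dense} and Theorem~\ref{main:quadric}]
The algebraic subgroups $\PGL_3(\kk)$ and $\Aut(\PP^1\times\PP^1)$ are closed \cite[Section~2]{BF}. By Lemma~\ref{lem:closed}, the groups listed in each theorem are therefore closed and distinct.

A closed subgroup that strictly contains $\PGL_3(\kk)$ contains the generators of $C_3$ given in Theorem~\ref{main:generators}, by Proposition~\ref{pro:shears} and Corollary~\ref{cor:cube}. A closed subgroup that strictly contains $\Aut(\PP^1\times\PP^1)$ contains the generators of $C_2$, by Proposition~\ref{pro:quadric}. Both theorems now follow from Proposition~\ref{pro:maximal}. The corollary is Theorem~\ref{main:plane} applied to the closure of the group generated by $\PGL_3(\kk)$ and $f$.
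\end{proof}

\section{Higher dimensions}

Mella and Polastri \cite{MP} proved that any two birational embeddings of a variety in codimension at least two differ by a Cremona transformation. We need a version of this in which only shears are used, and we combine it with a degeneration along the embedded variety.

\begin{proposition}\label{pro:stable}
Let $n=m+2\geq3$, and write the coordinates as $(x,y,z)$ with $x=(x_1,\dots,x_m)$. For every $g\in\Cr_m(\kk)$, the transformation $(g(x),y/J(g),z)$ belongs to $G_{\min}$.
\end{proposition}

\begin{proof}
Put $L=\kk(x)$. An $n$-tuple of generators of the field $L$ defines a birational embedding $\A^m\rat\A^n$. Suppose that $n-1$ of its entries already generate $L$. Then a shear in the remaining coordinate replaces the remaining entry by any prescribed element of $L$, and it can be chosen to be a local isomorphism at the generic point of the image.

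By the exchange lemma, there are transcendence bases $B_0=(x_1,\dots,x_m)$, $B_1,\dots,B_m=(g_1,\dots,g_m)$ of $L$ such that $B_j$ is obtained from $B_{j-1}$ by replacing one of the $x_i$ by $g_j$. A general linear combination $\theta$ of the $x_i$ is a primitive element for all the extensions $L/\kk(B_j)$. So shears and permutations of coordinates realise the steps
\[
(B_0,0,0)\to(B_0,\theta,0),\qquad (B_{j-1},\theta,0)\to(B_{j-1},\theta,g_j)\to(B_j,\theta,0),
\]
and finally $(B_m,\theta,0)\to(B_m,0,0)$. Their composition is an element $\Phi\in G_{\min}$ with Jacobian $\pm1$. It is a local isomorphism at the generic point of $\{y=z=0\}$ and satisfies $\Phi(x,0,0)=(g(x),0,0)$. Changing the sign of its last component if necessary, we have $J(\Phi)=1$.

For $w=(0,\dots,0,1,1)$, Lemma~\ref{lem:initial} gives $(g(x),A\cdot(y,z))\in G_{\min}$, where $A\in\GL_2(L)$ and $\det A=1/J(g)$. The group $\SL_2(L)$ is generated by elementary matrices, so it lies in $G_{\min}$. Hence we may replace $A$ by any matrix with the same determinant.
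\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:higher}]
The first assertion is Proposition~\ref{pro:shears}, and the second follows from Lemma~\ref{lem:closed}. By the chain rule, $g\mapsto(g(x),y/J(g),z)$ is an injective homomorphism from $\Cr_{n-2}(\kk)$ to $\Cr_n(\kk)$. Its image lies in $G_{\min}$ by Proposition~\ref{pro:stable}.
\end{proof}

For $n=2$ we have $G_{\min}=C_3$. We do not know how many closed subgroups lie between $G_{\min}$ and $\Cr_n(\kk)$ when $n\geq3$.

\end{document}
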